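\documentclass[11pt,a4paper]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\eps}{\varepsilon}
\begin{document}
\title{Convex Polyhedra on a Quasi-Polynomial Grid}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Every three-dimensional convex polytope with $n$ vertices is combinatorially equivalent to one whose vertices have integer coordinates of size $2^{(\log n)^{O(1)}}$. The best previous bound was exponential. The polytope is obtained by rounding a real realization in which many edges are parallel to a coordinate plane. The main step is a theorem on solving the vertex--face incidence equations in integers, one bounded piece at a time.
\end{abstract}

\section{Introduction}
A \emph{realization} of a three-connected planar graph is a convex polytope in $\mathbb R^3$ that has this graph. By Steinitz's theorem a realization exists, even with integer vertices. We bound the size of these integers.

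\begin{theorem}\label{main}
There is a constant $C$ such that every three-connected planar graph with $n$ vertices has a realization with integer coordinates of absolute value at most $2^{(\log_2 n)^C}$.
\end{theorem}

There is no restriction on vertex degrees or face sizes. The proof uses compactness arguments, and we make no attempt to estimate~$C$.

The main idea is as follows. Write the plane of a face $f$ as $z=\xi_fy+\eta_fx+\zeta_f$. If we fix $x_v$ for all vertices and $\xi_f$ for all faces, the incidence conditions
\begin{equation}\label{contact}
z_v-\xi_fy_v=\zeta_f+\eta_fx_v\qquad(v\in f)
\end{equation}
are linear in the other unknowns. There are about as many equations as unknowns, so one expects exponential denominators. However, if an edge $uv$ between faces $f,g$ has $x_u=x_v$ and $\xi_f=\xi_g$, then one of its four equations is redundant. We call such an edge a \emph{cross}. After simplifying the graph (Section~\ref{simplify}), we construct a well-conditioned real realization with crosses or triangles everywhere (Section~\ref{rough}). This leaves enough freedom to round it in $O(\log n)$ steps (Section~\ref{fine}). The theorem that permits each step is proved in Section~\ref{solving}.

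\paragraph{Historic context.}
Onn and Sturmfels~\cite{OS} and Richter-Gebert~\cite{RG} obtained integer realizations by lifting Tutte's equilibrium drawings~\cite{Tu}. Rib\'o Mor, Rote and Schulz~\cite{RRS} made this method singly exponential. Together with the work of Buchin and Schulz~\cite{BS}, it gives the best known general bound, $O(147.71^n)$.

A realization projects to a drawing with strictly convex faces. B\'ar\'any and Rote~\cite{BR} constructed such drawings on an $O(n^2)\times O(n^2)$ grid by a rough and a fine perturbation; see also~\cite{BGMS}. They pointed out the exponential gap between this bound and the bounds for polytopes. Since then, polynomial bounds have been found for stacked polytopes by Demaine and Schulz~\cite{DS} and for their duals by Igamberdiev and Schulz~\cite{IS}. Pak and Wilson~\cite{PW} gave subexponential bounds for certain triangulations. All these polytopes are simplicial or simple, so their vertices or their face planes can be perturbed freely. In general neither is possible.

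Several ingredients below have predecessors. Gluing along small cuts with logarithmic depth is in the spirit of~\cite{DS}, and decompositions into tripods appear in~\cite{DJ}. The matrix of~\eqref{contact} is that of $(2,2)$-bipartite rigidity~\cite{KNN}. Differentiating a stress that persists generically is a device from rigidity theory~\cite{Co}. Our use of typical edges follows the idea of local limits~\cite{BeS}.

\section{Preliminaries}
Throughout, $n$ is a large upper bound on the number of vertices. A number is \emph{moderate} if its absolute value is at most $2^{(\log n)^{O(1)}}$, and \emph{substantial} if its reciprocal is moderate. \emph{Bounded} means bounded independently of $n$ and of the graph.

\subsection{Caps}
A \emph{rooted graph} $G$ is a three-connected plane graph whose outer face is a triangle $a_1a_2a_3$. The $a_i$ are the \emph{roots}. The three inner faces at the outer edges are the \emph{side faces}. A \emph{cap} is a realization in which the planes of the side faces meet in a point $o$ such that the tetrahedron $a_1a_2a_3o$ contains the polytope. We will prove the following uniform statement.

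\begin{theorem}\label{caps}
There is a moderate integer $M(n)$ such that every rooted graph with at most $n$ vertices has a cap whose vertices have barycentric coordinates in $\Z/M(n)$ with respect to $a_1a_2a_3o$.
\end{theorem}

Vertices and faces of $G$ are called \emph{elements}. They are the nodes of the bipartite incidence graph~$Q$, whose edges we call \emph{contacts}. Every edge of $G$ corresponds to a quadrilateral face of $Q$, its \emph{tile}. By three-connectivity, every 4-cycle of $Q$ bounds a tile.

\subsection{Equilibrium Drawings with Good Resolution}
Give positive weights to the inner edges of a rooted graph, fix the roots, and put every other vertex at the weighted average of its neighbors. The result is a strictly convex drawing~\cite{Tu}. The same holds for the part of the graph inside any cycle that is fixed as a strictly convex polygon. By the Maxwell--Cremona correspondence~\cite{RG}, the drawing of the rooted graph lifts to a cap in which the gradient jumps across each edge by its weight times its length.

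\begin{lemma}\label{forest}
Let $t$ be an inner vertex of a rooted graph. There are three paths from $t$ to the roots, disjoint apart from $t$ and called \emph{rails}, and a forest $T$ that connects every other vertex to exactly one rail vertex, with the following property. Every inner vertex has three internally disjoint paths to the roots with $O(\log n)$ edges outside $T$ and the rails.
\end{lemma}
\begin{proof}
In Felsner's Schnyder embedding~\cite{Fe}, each inner vertex has outgoing edges of colors $1,2,3$. Along an edge of color $i$, the $i$-th barycentric coordinate increases and the other two do not. (This is the Three Wedges Property of~\cite{BR}.) Following color $i$ from $v$ gives a path $P_i(v)$ to $a_i$. By comparing coordinates, we see that the three paths from $v$ meet only in $v$, that two monochromatic paths can intersect only in a subpath, and that
\begin{quote}
$(*)$ a vertex of $P_2(v)-v$ and a vertex of $P_3(v)-v$ never lie on a common path of color~1, and likewise for the other colors.
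\end{quote}

Take the $P_i(t)$ as rails and call their vertices \emph{used}. The \emph{tripod} of an unused vertex consists of its three paths up to the first used vertices, its \emph{feet}. When we add a tripod, its vertices become used, and its edges enter $T$ except for the last edges of colors 2 and~3. In each component of unused vertices there are two paths of color~1 whose removal leaves components of at most $2/3$ the size~\cite[Lemma~2]{LT}. We cover the first path with one tripod. This leaves at most three unused stretches of the second, which we cover with one tripod each. Then we recurse.

Let $H(v)$ consist of the outer triangle, the rails, and the $O(\log n)$ tripods that were placed in components containing $v$. By $(*)$, the feet of a tripod never lie on a single leg of an earlier one. Hence any union of graphs $H(v)$ is a subdivision of a three-connected graph. If $v$ has degree at least 3 in $H(v)$, we are done. Otherwise, by $(*)$, an outgoing edge $vv'$ ends outside the leg of $v$, and we use $H(v)\cup H(v')+vv'$.
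\end{proof}

\begin{lemma}\label{area}
Consider an equilibrium drawing in which any three boundary vertices span a substantial area and all weights are moderate and substantial. Let $T$ be a forest connecting each vertex to exactly one boundary vertex. Suppose that all but a bounded number of edges outside $T$ weigh at most $n^{-3}$ times the least weight in $T$. If three vertices of a face have disjoint paths to the boundary with $O(\log n)$ edges outside $T$, they span a substantial area.
\end{lemma}
\begin{proof}
Choose a forest rooted at the boundary with probability proportional to the product $\omega$ of its weights. By the all-minors matrix-tree theorem~\cite{Ch}, the area equals the expected signed area spanned by the roots of the three vertices. By planarity no term is negative. Extend the given paths to a forest by edges of $T$. Its weight is a substantial fraction of $\omega(T)$. The total weight of all forests is at most $\omega(T)\prod_{e\notin T}(1+n\omega_e/\min_T\omega)$, a moderate multiple of $\omega(T)$.
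\end{proof}

\subsection{Typical Edges}
Two edges of a plane graph are \emph{consecutive} if they follow each other around a node. This relation is a planar graph of degree at most~4, and \emph{balls} of edges refer to it. Consider a sequence of plane graphs with $m\to\infty$ edges and bounded edge multiplicities. A statement holds for \emph{typical} edges if, for every $\eta>0$, it holds for all but $\eta m$ edges once $m$ is large. Bounds in the statement may depend on $\eta$ and on parameters that were fixed earlier.

\begin{lemma}\label{typical}
After passing to a subsequence, one can call $o(m)$ nodes, with degrees tending to infinity, \emph{hubs}, so that the following holds for all fixed $R$ and $L$.
\begin{enumerate}
\item[\rm(i)] The ball of radius $R$ around a typical edge meets at most two hubs, and its other nodes have bounded degree.
\item[\rm(ii)] If it meets two hubs $u,v$, it lies in a \emph{strip}. This is a disk with a bounded number of edges and no other hub, which is bounded and subdivided by internally disjoint $u$--$v$ paths of length at most $2R+1$, called \emph{cuts}. There are $L$ cuts on each side of the ball.
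\end{enumerate}
The ball and the strip avoid any prescribed $o(m)$ edges, and any $o(m)$ points other than hubs.
\end{lemma}
\begin{proof}
Choose the subsequence so that the fraction of edge ends at nodes of each given degree converges, and let the degree threshold for hubs grow slowly. Balls have bounded size, so typical balls avoid any $o(m)$ edges, and the degree bound follows. By planarity there are only $o(m)$ disjoint balls meeting three hubs. This proves~(i).

For (ii), take a maximal family of internally disjoint paths of length at most $2R+1$ between hubs, with no hub inside. A typical ball that meets $u$ and $v$ meets a $u$--$v$ path of the family. The family forms a plane multigraph on $o(m)$ nodes, so all but $o(m)$ of its faces are disks bounded by two paths. At most $m/D$ faces contain more than $D$ edges, and $o(m)$ contain a prescribed edge or point.
\end{proof}

\section{Simplifying the Graph}\label{simplify}
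\subsection{Separating Triples}\label{lobes}
A \emph{lobe} is a nonempty set $Y$ of inner vertices whose set $N(Y)$ of outside neighbors has three elements, the least possible number. By planarity, $Y$ is the only component of $G-N(Y)$ without roots. By submodularity of $|N|$, the union and the intersection of two intersecting lobes are lobes.

The lobes that contain more than $3/4$ of the inner vertices have a common vertex. Indeed, if several of them intersect in a lobe $Y$, then three of them do, one missing each vertex of $N(Y)$. So $Y$ has more than a quarter of the inner vertices and meets the next such lobe. By Euler's formula, the common intersection contains a vertex $t$ of degree at most~5. We fix this vertex.

The maximal lobes that avoid $t$ are disjoint. The union of two of them has at least four neighbors, so they are joined by at most one edge. Contract each of them, singletons included, to a vertex of degree~3. We call the resulting rooted graph the \emph{core}.

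Given a realization of the core, consider at each contracted vertex the tetrahedron spanned with its three neighbors. If a neighbor is contracted too, use the midpoint of the edge instead. These tetrahedra have disjoint interiors. For a lobe $Y$, the graph on $Y\cup N(Y)$, with $N(Y)$ completed to a triangle, is a rooted graph with at most $3n/4+3$ vertices. Replacing each tetrahedron by an affine image of a cap of this graph gives a realization of~$G$. Thus, if $M'(n)$ is a common denominator for the caps of all cores, we can take
\[M(n)=2M'(n)\,M(\lfloor 3n/4\rfloor+3),\]
and it suffices to prove Theorem~\ref{caps} for cores.

\begin{lemma}\label{core}
In the core, every lobe that avoids $t$ and has more than one vertex is contained in a lobe of at most four vertices, one of which lies on a triangular face.
\end{lemma}
\begin{proof}
Enlarge the lobe $Y$ as long as a contracted vertex of $N(Y)$ has two neighbors in $Y$. Then each contracted vertex of $N(Y)$ has exactly one neighbor in $Y$. Mark this neighbor if it is not contracted. Let $N'$ arise from $N(Y)$ by replacing these vertices by their marked neighbors. The unmarked part of $Y$ comes from a set with at most three neighbors in $G$. It is therefore empty or a single contracted vertex $z$, and $|Y|\le4$.

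If $z$ exists, then $N(z)=N'$, and a marked vertex needs a neighbor in $N'$ to have degree~3. If not, the degrees force $N'$ to be a 3-cycle. In both cases there is a 3-cycle all of whose edges meet $Y$. It encloses at most two vertices, which yields a triangular face at~$Y$.
\end{proof}

\subsection{Ladders and Zigzags}
Two periodic patterns need separate treatment. Both consist of inner vertices of degree~3 other than $t$. A \emph{ladder} is a sequence of edges $b_ic_i$ such that all $b_ib_{i+1}c_{i+1}c_i$ are faces. A \emph{zigzag} is a path whose vertices are alternately adjacent to two vertices $u$ and $v$, such that any three successive vertices form a face with $u$ or~$v$.

Shorten every maximal ladder or zigzag of length more than 50 in the core to length 30 or 31, keeping the parity. We call the result \emph{reduced}. Any three vertices miss a stretch of each shortened pattern at which the removed part can be put back. Hence the reduced graph is three-connected and satisfies Lemma~\ref{core}.

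\begin{lemma}\label{lengthen}
From a realization of the reduced graph with moderate integer coordinates, one obtains a realization of the core by small local changes that introduce only a moderate power of~$2$ as denominator.
\end{lemma}
\begin{proof}
For a ladder, take an edge $bc$ in its middle. Let $f\ni b$ and $g\ni c$ be the faces not containing this edge, and let $b',b''$ be the neighbors of $b$ on $f$. Cut off the corner of $f$ along the convex chain
\[b+\theta i^2(b'-b)+\theta(j-i)^2(b''-b),\qquad i=0,\dots,j,\]
and extend the cuts parallel to $bc$ until they meet $g$. This adds $j$ edges to the ladder. The projection to $g$ divides by a single moderate integer $q$, so we take $\theta=q2^{-k}$.

For a zigzag, take successive vertices $w_0w_1w_2w_3$ in its middle, with $w_1$ adjacent to $u$. Use affine coordinates $(r,z)\in\mathbb R^2\times\mathbb R$ with $v=(0,0)$ and $u=(0,1)$. The faces at $u$ and $v$ give inequalities $\alpha\cdot r\le1-z$ and $\beta\cdot r\le z$. An edge of the zigzag projects into the line $\gamma\cdot r=1$, where $\gamma=\alpha+\beta$ comes from its two faces. Convexity means that these points $\gamma$ form a convex chain, along which $\alpha$ and $\beta$ change alternately.

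Let $\alpha,\beta,\gamma$ belong to $w_1w_2$. To add $2j\ge6$ vertices, choose a strictly convex arc $\gamma_0,\dots,\gamma_j$ of small diameter $\theta$, with edge directions strictly between those of the old chain at $\gamma$. Put $z_i=\frac12+i\theta^2$, and translate the arc so that $z_0\gamma_0+(1-z_j)\gamma_j=\gamma$. After a shear of the $z$-coordinate, $\beta=z_0\gamma_0$ and $\alpha=(1-z_j)\gamma_j$. Add the planes $\alpha_i=(1-z_i)\gamma_i$ and $\beta_i=z_i\gamma_i$. The point $\alpha_i+\beta_{i+1}$ lies just outside the segment $\gamma_i\gamma_{i+1}$, so we get the longer zigzag, with substantial margins.

It remains to round. Move the new $w_1,w_2$ to nearby dyadic points on the old lines $w_0w_1$ and $w_2w_3$. Choose the coordinates so that they are $((1,0),z_0)$ and $((0,1),z_j)$, with $z_0,z_j$ dyadic. The old planes determine $\gamma_0$ and $\gamma_j$. Write $\gamma_i=n_i/h_i$, with primitive integer vectors $n_0,n_j$; then $h_0,h_j$ are integers. For $0\le i<j$, the two new vertices at heights $z_i$ and $z_{i+1}$ are given by
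\[(n_i\cdot r,\ n_{i+1}\cdot r)=\Bigl(h_i,\ h_{i+1}\frac{z_i}{z_{i+1}}\Bigr)
\quad\text{and}\quad\Bigl(h_i\frac{1-z_{i+1}}{1-z_i},\ h_{i+1}\Bigr).\]
Approximate the remaining $n_i$ and $z_i$ by dyadic values such that $|\det(n_0,n_1)|=|\det(n_{j-1},n_j)|=1$, and such that $(1-z_1)/(1-z_0)$ and $z_{j-1}/z_j$ are dyadic. Finally, approximate each remaining $h_i$ by a dyadic multiple of the boundedly many denominators by which it is divided.
\end{proof}

From now on $G$ is a reduced graph. We may assume that it is large, since finitely many graphs have rational caps with a common denominator. We note one consequence of Lemma~\ref{core}.
\begin{quote}
\emph{The Short Paths Property.} Two elements of $Q$ are joined by only a bounded number of internally disjoint paths of length at most~3.
\end{quote}
For length~2 this is clear. Among many paths of length~3, two would enclose five others but neither $t$ nor the outer face, and thus enclose a lobe that is too large. Only $o(m)$ pairs of hubs have strips, so $o(m)$ elements meet all their short paths. Whenever we apply Lemma~\ref{typical} inside $Q$, we may therefore assume that strips are \emph{clean}: they avoid $t$ and the outer face, and no path of length at most~3 in $Q$ joins the two hubs through the strip.

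\section{The Rough Realization}\label{rough}
\subsection{Where to Put the Crosses}
We fix a second inner vertex $t'$ of degree at most 6, which will be specified in Theorem~\ref{reduce}. None of the constants below depends on it. A tile is \emph{special} if it is within 40 steps, across contacts, of a tile at $t$, at $t'$, or at a triangular face. By Lemma~\ref{core}, a lobe that avoids $t$ and meets a non-special tile is a single vertex. A \emph{gate} is a vertex of $N(Y)$ for a lobe $Y\ni t$. A gate lies on every system of rails from $t$, and on a 6-cycle of $Q$ that separates $t$ from the outer face.

Consider a connected set of non-special tiles. An element on these tiles is \emph{interior} if all its tiles belong to the set, and a \emph{boundary} element otherwise. A \emph{passage} is a path in $Q$ between boundary elements through interior elements. An interior vertex $w$ is \emph{clear} if it lies on no passage of length at most~4, and no interior element of a tile at $w$ lies on a passage of length at most~3. The set of tiles is a \emph{site} in the following two cases.
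\begin{enumerate}
\item[I.] It contains five clear vertices that are not gates, at mutual distance at least 10 through interior elements, whose tiles contain at most two boundary elements altogether.
\item[II.] For given rails from $t$, it contains an edge between two different rails with clear ends. Both faces of this edge are interior and have all their vertices on the rails. The four rail neighbors of its ends are interior gates.
\end{enumerate}

\begin{lemma}\label{sites}
There is a constant $r_0$ such that, for any rails from $t$, every nonempty set $\mathcal T$ of non-special tiles with at most $|\mathcal T|/r_0$ contacts on its boundary contains a site with at most $r_0$ tiles.
\end{lemma}
\begin{proof}
Take a sequence of counterexamples and apply Lemma~\ref{typical} to the contacts of their tiles. We look for a site among the tiles at the non-hub elements of a large typical ball. Near its center, the only boundary elements are the hubs, and there is no passage of length at most~3. Call a vertex \emph{short} if it lies inside a path of length~4 between hubs.

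Suppose that $\Omega(m)$ vertices are neither short nor gates. Then some typical balls contain arbitrarily many of them, and we find a site of type~I. So we may assume that in typical balls every non-hub vertex is short or a gate.

Case 1. The ball contains a short vertex. It lies in a clean strip between two hubs of the same kind. The 6-cycle of a gate in the middle of the strip cannot stay inside the strip, so it passes through both hubs, and the gate is short as well. If the hubs are faces, every vertex lies on one of them. If they are vertices, the other vertices are linearly ordered by their separating paths of length~4, so they form a path. As there are no triangles, we have a long ladder or zigzag. This is impossible.

Case 2. All non-hub vertices of the ball are gates. Then they lie on the rails. So does a hub vertex, since otherwise it would bypass one of its many neighbors. No edge can bypass a gate, so every non-hub vertex has an edge to another rail. If, for two successive vertices of a rail, all these edges ended at hubs, there would be a triangle or a short vertex. So there is an edge between two rails with non-hub ends. A face has at most two such edges, and a hub has at most two rail neighbors. Hence, typically, neither the faces of this edge nor the rail neighbors of its ends are hubs. This is a site of type~II.
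\end{proof}

Choose a maximal family of disjoint sites of type~I with at most $r_0$ tiles, and let $W$ consist of their distinguished vertices. We claim that $G-W$ is a subdivision of a rooted graph. A separation of order at most two gives a cycle in $Q$ through $j\ge1$ vertices of $W$, of length at most $2j+4$. For $j\ge2$, such a cycle has length at least $5j$. So $j=1$, and the separation cuts off a lobe adjacent to a vertex of $W$. This lobe is a single vertex. Suppressing it creates no parallel edges, because there is no triangle nearby.

Apply Lemma~\ref{forest} to this rooted graph and $t$. Extend the family of sites by a maximal number of disjoint sites of type~II with at most $r_0$ tiles. If there is none, apply Lemma~\ref{forest} with $t'$ instead. We call the common end of the final rails the \emph{tip}. The rails divide the graph into three \emph{sectors}.

\begin{lemma}\label{heights}
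One can extend $T$ to all of $G$, and choose heights $x_v$ and substantial weights $c'_e>0$ for the inner edges off the rails, with the following properties.
\begin{enumerate}
\item[\rm(i)] The heights increase along the rails from $0$ at the tip to $O(1)$ at the roots. They are harmonic for the weights $c'$ at all other vertices.
\item[\rm(ii)] The weights are $\Theta(1)$ on $T$ and $O(n^{-4})$ elsewhere.
\item[\rm(iii)] Each chosen site contains one edge whose ends have equal height. It has a clear end, and all elements of its tile are interior. On all other inner edges, the height difference is substantial.
\end{enumerate}
\end{lemma}
\begin{proof}
Direct the rails towards the roots and contract the edges of type~II. A directed cycle would run through a gate between two contracted edges. There it would leave a lobe, which it could never reenter. So we can rank the resulting vertices. Give each of them its rank divided by $n$ as its height, plus, except at the tip, an independent random amount from $[0,1/(2n)]$. Attach the subdivision vertices to $T$. Use the weights $1$ and $n^{-4}$ on $G-W$, and extend the heights harmonically.

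Let $p,q$ lie on a common inner face of $G-W$. Draw their sector in equilibrium, with its boundary on a parabola. By Lemma~\ref{forest}, Menger's theorem and Lemma~\ref{area}, the distance between $p$ and $q$ is substantial. So their harmonic measures on the rails differ substantially. Unless $pq$ is an edge of type~II, these two measures involve at most one end of any such edge, because its faces have all their vertices on the rails. Thus $x_p-x_q$ has a substantial coefficient in one of the random amounts. For some choice, all these differences are substantial.

Each $w\in W$ has a neighbor $w'$ that is neither its highest nor its lowest. Put $x_w=x_{w'}$ and add $ww'$ to $T$ with weight~1. Balance $w$ with very small weights on its other edges. The imbalance at its neighbors is passed along $T$ to the rails by small changes of weights. The heights are now one coordinate of a strictly convex equilibrium drawing of each sector, so every element has at most two level edges. Hence, in each site of type~I, one of the five edges $ww'$ has no boundary element on its tile. For the other four, we move $x_w$ by a much smaller substantial amount and balance again.
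\end{proof}

The edges in (iii) are our crosses. The two ends of a cross are a \emph{tied pair}, and so are its two faces. Elements of different crosses never lie on a common tile.

\subsection{Closing the Polytope}
Triangles are always planar, so we \emph{drop} all triangular faces other than the side faces from~\eqref{contact}. The \emph{position} of a remaining element is $x_v$ or $\xi_f$. We regard positions as variables, a tied pair sharing one variable.

\begin{lemma}\label{real}
Let $U$ be a bounded set of positions that includes those of the roots and side faces. Suppose that it includes that of the tip if and only if a site of type~II was chosen. Let $F\ne0$ be a polynomial of bounded degree in $U$. Then there are values for $U$ with $F\neq0$, and a box with substantial sides for the other positions, such that every point of the box is attained by a cap with the following properties.
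\begin{enumerate}
\item[\rm(i)] The side faces have the planes $z=\xi_fy+\xi_f^2x$. All coordinates and coefficients are moderate.
\item[\rm(ii)] It remains a cap under all perturbations below a substantial size that keep the faces planar.
\end{enumerate}
The values for $U$ are dyadic, with moderate numerators and denominators. They come from a list of $(\log n)^{O(1)}$ tuples that depends only on $n$.
\end{lemma}
\begin{proof}
\emph{The positions.} For an edge $e=uv$, let $f$ and $g$ be the faces on its left and right. In each sector, define $\theta_f$ by $\theta_f-\theta_g=c'_e(x_u-x_v)$, with $\theta=0$ on the side face. From now on we vary $x$ and $\theta$, keeping the ties, and let this equation define $c'_e$ for edges other than crosses.

After a small perturbation, distinct variables $x$ differ substantially, and so do distinct variables $\theta$ in a sector. Increasing piecewise linear maps with slopes in $[1,2]$ that fix $0$, applied to $x$ and to $\theta$, change the weights by bounded factors. So we can replace each gap between successive values that belong to $U$, or are $0$, by a number $j2^{-i}$ with $J\le j<2J$. Here $J$ is a large constant, and there are at least $J$ choices for each gap. In sector $i$, put
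\[\xi_f=\xi_i+\eps\theta_f,\]
where $\xi_i$ is one of $J$ fixed dyadic numbers near $i$, and $|\eps|$ is a sufficiently small substantial power of~2. Move the tip to height $\eps\tau$. In this proof, $O(\eps)$ hides moderate factors independent of~$\eps$.

\emph{The equations.} Put $c_e=(\xi_f-\xi_g)/(x_u-x_v)$, and $c_e=\eps c'_e$ on crosses. If $y$ is harmonic for $c$ at all inner vertices, then $\eta_f-\eta_g=-c_e(y_u-y_v)$ defines $\eta$, and integration gives a solution of~\eqref{contact} for all inner faces. Off the rails, $c_e=\eps c'_e$, up to a negligible change of $c'_e$ at the tip. On rail $i$ we can write $c_e=\mu_i/\Delta x+\eps c'_e$ with moderate $c'_e$, where the $\mu_i$ are the cyclic differences of $\xi_1,\xi_2,\xi_3$. The prescribed side planes meet in three lines through $o=0$, on which $y=s_ix$. We have $\sum\mu_i=\sum\mu_is_i=0$, and $\sum\mu_is_i^2\ne0$ since the $s_i$ are distinct.

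Prescribe $y=s_ix$ at $a_i$ and $y=\eps\upsilon$ at the tip, and let $y$ be harmonic elsewhere. The weights have a constant sign on each rail and in each sector. So the solution exists and equals $y^0+O(\eps)$, where $y^0=s_ix$ on rail $i$ and $y^0$ is harmonic in the sectors. Let $j_i=\sum_{e=a_iv}c_e(y_{a_i}-y_v)$. We need $j_i=\mu_is_i$ for all~$i$. This gives the right side planes, and it implies harmonicity at the tip.

Let $\psi=\gamma_i(x-\eps\tau)$ on rail $i$, extended harmonically. Green's identity gives
\[\sum_i\gamma_i(x_{a_i}-\eps\tau)(j_i-\mu_is_i)
=\eps\Bigl(\tau\sum_i\gamma_i\mu_is_i-\upsilon\sum_i\gamma_i\mu_i+\sum_ec'_e\,\Delta\psi\,\Delta y\Bigr).\]
For $\gamma=(1,1,1)$ this vanishes identically, since $x$ is harmonic at all inner vertices. For $\gamma=(s_1,s_2,s_3)$ it vanishes when
\begin{equation}\label{tau}
\tau\sum_i\mu_is_i^2=-\sum_ec'_e(\Delta y^0)^2+O(\eps),
\end{equation}
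and $\gamma=(1,0,0)$ then determines $\upsilon$. By contraction, there is a solution $(\tau,\upsilon)$ that depends on the other parameters with moderate derivatives.

\emph{Convexity.} Project parallel to a fixed direction $d$ inside the cone of the side planes, and let $h_f=d_z-\xi_fd_y-\eta_fd_x$. Our surface is the Maxwell--Cremona lifting of its projection, with weights $c_e/(h_fh_g)$. On the rails, these have a common sign because the cone is convex. For the right sign of $\eps$, all other weights have this sign too. So the projection is an equilibrium drawing, and the surface is a cap. Every vertex of $W$ and every subdivision vertex has three internally disjoint paths of bounded length to branch vertices of $G-W$. By Lemma~\ref{forest} and Menger's theorem, Lemma~\ref{area} therefore applies to any three vertices of a face, the forest being $T$ together with all but two rail edges. This proves~(ii).

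\emph{The height of the tip.} So far, $\tau$ is determined by the other parameters. If there is a cross of type~II, its weight does not influence $y^0$, and it has a substantial coefficient in~\eqref{tau}. By raising this one weight, which Lemma~\ref{area} permits, we can give $\tau$ any of $J$ values that depend only on $n$. We can keep this value while the other positions vary in a small box.

Otherwise, by Lemma~\ref{sites}, there is a cross or a dropped inner triangle. Vary the weight of the cross or the value $\xi_f$ of the triangle. The energy $\sum c_e(\Delta y)^2=\sum y_{a_i}j_i$ stays constant, and it is stationary in the inner values of $y$. Hence
\[\sum_e\dot c_e(\Delta y)^2=0.\]
A cross contributes $(\Delta y)^2$ to this sum. A triangle contributes $\pm\sum(\Delta y)^2/\Delta x$, summed around it. Up to sign, this is the square of twice its area in the $xy$-plane, divided by the product of the three $\Delta x$. Both amounts are substantial. The remaining terms are a moderate multiple of $\dot\tau$. So the height of the tip sweeps out a substantial interval, and we shrink the box of the other positions accordingly.

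We had at least $J$ choices for each of $|U|$ parameters, which determine $U$ by an invertible affine map. If $J>\deg F$, one choice has $F\ne0$.
\end{proof}

\section{The Fine Perturbation}\label{fine}
\subsection{Removing Equations}
Let $E$ be the space of polynomials spanned by $1,X,\Xi,X\Xi$. We picture a vertex as the line $X=x_v$, carrying the function $z_v-y_v\Xi$, and a face as the line $\Xi=\xi_f$, carrying the function $\zeta_f+\eta_fX$. Equation~\eqref{contact} says that the two functions agree where the lines meet. Restricting a member of $E$ to all lines gives a \emph{trivial solution}. The four lines of a cross pass through one point, and an \emph{assignment} of functions to the lines is always required to agree there. All other equations are called \emph{rows}. The \emph{defect} of an assignment at a row is the difference of the two sides. The six rows between roots and side faces are the \emph{root rows}.

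A \emph{cell} is either the set of the four elements of a cross or a single other element. A set $K$ of rows forms a plane graph on the cells. A \emph{piece} is a subset $\Pi\subset K$ without root rows. Its \emph{floats} are the components of $K\setminus\Pi$ with respect to being consecutive in $K$. A \emph{correction} for $\Pi$ is an assignment that agrees, for each float, with some trivial solution on the ends of its rows. It has no defect on $K\setminus\Pi$.

We say that $\Pi$ \emph{reduces} to $\Pi_0\subset\Pi$ if there are integer polynomials $F_0,F_1,F_2$ in the positions of its cells, with $F_0\neq0$ and with $F_1,F_2$ coprime over $\Q$, that have the following property. Let $F_0$ be nonzero at the given positions, let $\varphi$ be an assignment without defect on $\Pi_0$, and let $i\in\{1,2\}$. Then some correction has the same defects on $\Pi$ as $F_i\varphi$, and it is given by fixed linear forms in $\varphi$ whose coefficients are integer polynomials in the positions. The rows of $\Pi\setminus\Pi_0$ are said to be \emph{removed}.

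\begin{theorem}\label{reduce}
There is a constant $r$ with the following properties.
\begin{enumerate}
\item[\rm(i)] From every set $K$ of at least $r$ rows, one can remove at least half by reducing disjoint connected pieces of at most $r$ rows.
\item[\rm(ii)] If $G$ is large, $t'$ can be chosen so that, for any choice of crosses and any $K$ with fewer than $r$ rows, all rows at $t'$ can be removed by reducing one piece.
\end{enumerate}
\end{theorem}

The proof is given in Section~\ref{solving}. We use the theorem to obtain a chain $K_0\supset K_1\supset\dots\supset K_N$ with $N=O(\log n)$. It starts with all rows and ends with fewer than $r$ rows, none of them at $t'$. Let $U$ consist of the positions of the cells met by $K_N$, and also of $x_t$ if there is a site of type~II.

\subsection{Choosing the Positions}
The pieces have bounded size. So their polynomials come from a finite list, up to the names of the variables.

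\begin{lemma}\label{sieve}
There is a moderate integer $M_0$, depending only on $n$, and there are dyadic positions with moderate denominators as in Lemma~\ref{real}, such that for every piece, $F_0\ne0$ and the numerators of $F_1$ and $F_2$ have a greatest common divisor that divides $M_0$.
\end{lemma}
\begin{proof}
We substitute values for the variables and maintain three conditions for every piece. The polynomial $F_0$ is not zero; $F_1$ and $F_2$ are coprime over $\Q$ (if they are constants, not both zero); and no \emph{large} prime divides all coefficients of both.

First we substitute $U$. The first two conditions exclude only a hypersurface of bounded degree, which Lemma~\ref{real} avoids. Let $M_1$ be the product of the numerators of all nonzero coefficients that can arise from our finite list and the $(\log n)^{O(1)}$ tuples. We include in the list the minors of all systems of fewer than $r$ rows, and $\det(a_1,a_2,a_3)$. The number $M_1$ is moderate. A prime is large if it does not divide $M_1P!$, where $P$ is a sufficiently high power of $\log n$.

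Join two cells if they occur in a common piece. At each level, the incidence graph of pieces and cells is planar, so any $k$ cells span $O(k)$ joined pairs. Hence we can order the other variables so that each shares a piece with only $O(\log n)$ earlier ones. When a variable $u$ is reached, it then occurs in only $(\log n)^{O(1)}$ different triples $F_0,F_1,F_2$, up to the names of later variables.

For one triple, the first two conditions exclude a bounded number of values of $u$. The coefficients of $F_1$ and $F_2$ with respect to the later variables are polynomials in $u$ without a common factor. A polynomial combination of them is a moderate nonzero integer. Only its $(\log n)^{O(1)}$ prime divisors can violate the third condition, and each large one excludes a bounded number of residues. On a sufficiently fine dyadic grid, a fraction of at most $(\log n)^{O(1)}/P<1$ of the values is excluded.

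In the end, each greatest common divisor is moderate and has no large prime factor. It divides $M_0=(M_1P!)^k$ for some $k=(\log n)^{O(1)}$.
\end{proof}

\subsection{Rounding}
\begin{proof}[Proof of Theorem~\ref{caps}]
Fix the positions of Lemma~\ref{sieve}, and let $\varphi^*$ be the real cap of Lemma~\ref{real}. Its roots and side planes are dyadic, and we never change them. Round the free unknowns of the system $K_N$ to a fine dyadic grid and solve for the others. Round the cells not met by $K_N$ as well, starting with the common value at each cross. We get an assignment close to $\varphi^*$, without defect on $K_N$, whose denominators divide $M_1$ times a power of~2.

Suppose that $\varphi$ has no defect on $K_{j+1}$. For each piece of $K_j$, we can cancel the defects of $\varphi$ by a correction. By B\'ezout's identity, this multiplies the common denominator only by $M_0$ and a moderate power of~2. The corrections for a piece are the solutions of a linear system of bounded size with moderate integer entries. So we can choose one that exceeds the defects by at most a moderate factor. The root rows lie in one float, and we subtract the trivial solution of this float. Adding the corrections for all pieces removes all defects on $K_j$, and it multiplies the distance from $\varphi^*$ by a moderate factor.

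After $N=O(\log n)$ steps, all faces are planar. If the first grid was fine enough, we still have a cap. The common denominator is moderate and depends only on $n$. Passing to barycentric coordinates divides by $\det(a_1,a_2,a_3)$, whose numerator divides $M_1$. Lemma~\ref{lengthen} and Section~\ref{lobes} complete the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
If the graph has a triangular face, apply Theorem~\ref{caps}. Otherwise it has a vertex $w$ of degree~3. Replace $w$ by a triangle on its neighbors, make this the outer face, and pass to the reduced graph. By Lemma~\ref{real}(ii), its real caps lie in $x\ge2x_0$ for a substantial dyadic $x_0>0$ that depends only on $n$. The projective map
\[(x,y,z)\mapsto(1,y,z)/(x-x_0)\]
keeps them convex and preserves all $\xi_f$ and all ties. It sends $o$ to the other side of the outer triangle, where it serves as $w$. Apply Lemma~\ref{sieve} and the rounding in the new coordinates, including in $M_1$ the denominators of the new values of $U$ and of the root data. Then apply Lemma~\ref{lengthen} and insert the lobes by Theorem~\ref{caps}. A reduced graph of bounded size is treated in the same way, starting from any rational cap.
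\end{proof}

\section{Solving the Incidence Equations}\label{solving}
In this section we prove Theorem~\ref{reduce}. The obstacles to finding a correction are linear dependencies among the equations, or \emph{stresses}. We show that for generic positions they involve few rows. Then we deal with the stresses that appear when one polynomial in the positions vanishes.

\subsection{Counting}
Suppose that an end of a cross has degree 3, with other neighbors $p,q$ and third face $h$. If the faces $f,g$ of the cross are identified, the path $fphqg$ becomes a 4-cycle. We call it \emph{small}.

\begin{lemma}\label{four}
Identify some tied pairs in $Q$. A 4-cycle that neither passes through the outer face nor separates it from $t$ comes from a tile or is small.
\end{lemma}
\begin{proof}
Suppose that the cycle needs an identification. A passage that uses it has length at least~3, because one end of the cross is clear. So only one cross is involved, and the cycle is a path of length~4 between a tied pair. Close it through a third element of the cross, so that the resulting 6-cycle encloses the fourth element but neither $t$ nor the outer face. The enclosed vertices, if any, form a lobe, which must be a single vertex. An enclosed face would be a triangle. So the fourth element is a vertex of degree~3.
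\end{proof}

A \emph{frame} consists of some elements, now called \emph{beams}, and some rows between them. In the tile of a cross there may be a \emph{junction}, a node joined to all beams of the cross that are present. It is there whenever a tied pair is present. We also allow a tied pair to be \emph{merged} into one beam, provided that another element of the cross is absent. If this is a vertex of degree~3, a row of its small cycle must be absent too. The faces of a frame are called \emph{meshes}.

For counting, replace each junction by a path through its beams. This path consists of contacts or, if only a tied pair is present, of one \emph{diagonal}. The number of unknowns minus the number of equations is then $\Phi=2\cdot\#\text{beams}-\#\text{edges}$. For a connected frame with mesh lengths $l$, Euler's formula gives
\begin{equation}\label{euler}
2\Phi=\sum_b(4-\deg b)=8+\sum(l-4).
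\end{equation}

\begin{lemma}\label{sparse}
A frame has $O(\Phi)$ rows.
\end{lemma}
\begin{proof}
We may assume that it is connected and has at least two edges, so that all $l\ge4$. By Lemma~\ref{four}, all but two meshes of length~4 are tiles or small. A merged beam lies on at most two small meshes, and on one mesh that is neither small nor a tile. So by~\eqref{euler}, the set of meshes that are tiles has a boundary of length $O(\Phi)$. It contains no tile of a cross or of a dropped triangle. We may therefore delete from it the special tiles and the chosen sites, losing $O(\Phi)$ tiles. The rest contains no site with at most $r_0$ tiles, by maximality. By Lemma~\ref{sites} it has $O(\Phi)$ tiles.
\end{proof}

\subsection{Multiplying a Flex by a Stress}
We work over an algebraically closed field of characteristic~0. The positions are either \emph{generic}, or they are a generic point of an irreducible hypersurface $\pi=0$, in which case we work \emph{modulo}~$\pi$. For a beam $b$, let $\ell_b$ be $X-x_b$ or $\Xi-\xi_b$, and let $I_b\subset E$ consist of its multiples. Each row and each junction sits at a point $(x,\xi)$, for which we put $\ell=(X-x)(\Xi-\xi)$. There is a symmetric pairing on $E$ with $\langle\ell,A\rangle=A(x,\xi)$. It satisfies $I_b^\perp=I_b$, and $\hat F=\langle F,1\rangle$ is the coefficient of $X\Xi$ in $F$.

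We allow a frame to have further nodes, \emph{floats}, joined to beams by \emph{links}, without losing planarity. A piece gives such a frame on the elements of its cells, with links along the rows outside the piece. A \emph{stress} is an $E$-valued flow $F$ that is a multiple of $\ell$ on each row and junction edge, and lies in $I_b$ on each link at $b$. By the pairing, the stresses of a piece are exactly the linear dependencies among the equations for a correction with prescribed defects. On a beam without links, the flow either cancels at each point or acts at three or more distinct points.

Given a stress, we always discard rows and links without flow, junctions with neither flow nor a tied pair, and beams with neither rows nor links. We treat the components separately. By planarity, $F$ is then the jump of a potential $S_\nu\in E$ on the meshes $\nu$. Put $s_\nu=\hat S_\nu$. Projective transformations of the $X$-axis and the $\Xi$-axis act on $E$ and preserve stresses. After sufficiently general ones,
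\begin{equation}\label{general}
s_\nu=s_{\nu'}\quad\text{implies}\quad S_\nu=S_{\nu'}.
\end{equation}

A \emph{flex} is an assignment without defects, together with an \emph{affine} function of $(X,\Xi)$ for each float that agrees with the linked beams. It is \emph{flat} if it is given by a single affine function. Let $V$ be the space of flexes modulo flat ones.

\begin{lemma}\label{operator}
There are a subspace $V_0\subset V$ and a linear map $\Lambda\colon V_0\to V$ such that $\Lambda\varphi-s_\nu\varphi$ agrees with an affine function around every mesh $\nu$. For generic positions $V_0=V$. Modulo $\pi$, the codimension of $V_0$ is at most~$1$.
\end{lemma}
\begin{proof}
For a flex $\varphi$, give each edge $e$ an affine function $A_e$ that agrees with $\varphi$ on the beams and floats at its ends. Consider $\hat F_eA_e$ as a flow. Its net outflow is $0$ at a float, of the form $\kappa\ell_b$ at a beam, and of the form $\kappa(X-x)+\kappa'(\Xi-\xi)$ at a junction.

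Let $\partial$ be a derivation of the field, and sum $\langle\partial F_e,A_e\rangle$ over the edges leaving a node. Since $\partial F$ is a flow, we may subtract a common function from all these $A_e$. At a float we get~0. At a vertex $b$, differentiating $\langle F_e,\ell_b\rangle=0$ gives $\langle\partial F_e,\ell_b\rangle=\hat F_e\,\partial x_b$, so we get $\kappa\,\partial x_b$. At a face we get $\kappa\,\partial\xi_b$, and at a junction $\kappa\,\partial x+\kappa'\partial\xi$. The total over all nodes is zero.

Add up the coefficients $\kappa$ that belong to each variable. The resulting vector is zero for generic positions, and it is a multiple of the gradient of $\pi$ otherwise. Let $V_0$ be the subspace on which it is zero. On $V_0$ we can restore conservation by adding multiples of $\ell_b$ on the junction edges. So the flow has a potential $B_\nu$. On each beam or float around $\nu$, put
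\[\Lambda\varphi=s_\nu\varphi-B_\nu.\]
This does not depend on $\nu$, and it is a flex. It is flat if $\varphi$ is flat.
\end{proof}

\begin{lemma}\label{split}
If $\Lambda$ has an eigenvector, then the rows and links, with their flows, can be distributed among stresses of frames with fewer beams and floats. Each float goes to only one of them. If there are no floats, at least two of them receive rows.
\end{lemma}
\begin{proof}
Let $\varphi$ be an eigenvector with eigenvalue $\lambda$. By~\eqref{general}, all meshes with $s_\nu=\lambda$ have the same potential, which we normalize to $0$. Around every other mesh, $\varphi$ agrees with an affine function $A_\nu$. For an affine function $A$, let $S^A_\nu=S_\nu$ if $A_\nu=A$, and $S_\nu^A=0$ otherwise. If $A_\nu$ is defined on both sides of a row or link, the two functions are equal. So the flow of each row and link appears in exactly one $S^A$. The flow of $S^A$ involves only beams and floats on which $\varphi=A$. These are not all of them, since $\varphi$ is not flat.

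It remains to check the junctions. By conservation, the flow of $S^A$ on the edge to a beam $b$ lies in $I_b$. Around a junction, the $S_\nu$ are congruent modulo $\ell$. If they are multiples of $\ell$, there is nothing to do. Otherwise all $A_\nu$ are defined there. On the edges where the value $A$ begins or ends, the flow is congruent to $\pm S_\nu$. For a vertex $v$ and a face $f$, the intersection $I_v\cap I_f$ is spanned by $\ell$. So these edges lead to a tied pair, and we merge it.

On the other side of this pair, $\varphi$ agrees with one function $A'\ne A$ that coincides with $A$ only on the line of the pair. Hence the element of the cross on that side is absent from the new frame. If it is a vertex of degree~3, so is the first row of its small cycle.
\end{proof}

Both lemmas remain true if, at the outset, we identify two further beams of the same kind across a mesh, provided that at most one of them is tied. For generic positions, we can split until $V=0$ in every part. This has two consequences.

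\begin{lemma}\label{generic}
Consider a stress for generic positions.
\begin{enumerate}
\item[\rm(i)] If there are no floats, every row with flow shares its point with another row or a junction. (This is impossible without a further identification.)
\item[\rm(ii)] If there are $k$ linked pairs of a beam and a float, only $O(k)$ rows have flow.
\end{enumerate}
\end{lemma}
\begin{proof}
In a part without floats, $X\Xi$ is a flex. It is flat only if all beams pass through one point, where the flows must then cancel. This proves~(i). In a part with floats, a flex that vanishes on the floats and linked beams is zero. So $\Phi$ is at most twice the number of linked beams, and Lemma~\ref{sparse} gives~(ii).
\end{proof}

\subsection{Stresses in a Strip}
\begin{lemma}\label{same}
Consider a clean strip between two vertices $u,v$, and a stress in it modulo $x_u-x_v$. If there are links only at $u$ and $v$, no row has flow. If there are also links at the two bounding cuts, the number of rows with flow that are not at $u$ or $v$ is bounded in terms of the length of these cuts. The same holds for two faces.
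\end{lemma}
\begin{proof}
Identify $u$ and $v$ outside the strip, so that the positions are generic. In the first case the flows on the links cancel. By Lemma~\ref{generic}(i), only rows at the hubs have flow. The other end of such a row is adjacent to only one hub. It has at most one other point with flow, its junction, so the flow is zero.

In the second case, attach the links at each cut to one float, and link both floats to $u$. Conservation determines the flows on these two links, and their sum lies in $I_u$. If both lie in $I_u$, the proof of Lemma~\ref{generic}(ii) applies. Parts without floats contain only rows at the hubs, and in the other parts we separate $u$ and $v$ again before counting.

Otherwise one of them is some $\rho\notin I_u$. Our general coordinates can be chosen so that $\langle\rho,\ell_u\rangle\ne0$. For any flex, the functions $A,A'$ on the two floats differ by a multiple of $\ell_u$. Summing $\langle F_e,A_e\rangle$ over all nodes gives $\langle\rho,A-A'\rangle=0$, so $A=A'$. In the proof of Lemma~\ref{operator} we can then subtract $A$ at $u$, and the two links contribute nothing. In Lemma~\ref{split} they go to the same part. So the argument applies again.
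\end{proof}

\begin{lemma}\label{mixed}
Consider a clean strip between a vertex $v$ and a face $f$, and a stress in its middle, modulo any $\pi$, with links only at $v$ and $f$. Then no row has flow.
\end{lemma}
\begin{proof}
The total flow on the links at $v$ lies in $I_v\cap I_f$. So we can replace all links by a \emph{virtual} row $vf$ outside the strip.

Case 1. $\pi$ is the difference of the positions of two elements $p,q$ on a common tile. Say that $q$ is not tied. Identify them across the tile. By Lemma~\ref{generic}(i), all rows with flow lie on their common line, and on each beam that crosses this line, the flow cancels there. Suppose that the virtual row has flow, say with $v$ on the line. Then $f$ has a row with flow to another vertex $v'$ on the line. This vertex needs a second row $v'h$ with flow, which must be cancelled by $vh$. The path $vhv'f$ contradicts cleanness.

Otherwise, if any row has flow, $q$ has three neighbors in common with $p$ and the element tied to $p$. It has at most two in common with each, so there is a 4-cycle that needs the identification of this tied pair. By Lemma~\ref{four} it is small. But then each beam of the pair has only one row that can have flow, which is impossible.

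Case 2. $\pi$ is any other polynomial. We claim that if $\Lambda$ has no eigenvector, then all meshes have length~4. This is meant for any frame in the strip that carries a stress, with or without the virtual row.

Suppose that $\Phi\ge5$. The stress is a dependency, so $\dim V\ge\Phi+1-3\ge3$. Since there is no eigenvector, $V_0$ is a hyperplane and all $\Lambda-s$ are injective. By the Kronecker normal form, $V$ is the space of polynomials of degree at most $d\ge2$, with $\Lambda$ acting as multiplication by the variable. Hence any three of the hyperplanes $(\Lambda-s)V_0$ have independent equations.

Call a beam \emph{exceptional} if two of its edges sit at the same point. Then $\pi$ is a difference, and the beam is a common neighbor of the two positions involved. Apart from one hub, any two exceptional beams form a small cycle by Lemma~\ref{four}, so exactly one of the two is merged. Thus there are at most three exceptional beams.

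Treat a junction without a tied pair as a row. A non-exceptional beam that is not on a junction has degree at least~3, and we show that it has degree at least~4. Suppose that it is a face with three neighbors $v_1,v_2,v_3$; the case of a vertex is symmetric. The three meshes around it have distinct $s_\nu$. The functional $y_{v_i}-y_{v_{i+1}}$ vanishes on $(\Lambda-s_\nu)V_0$ for the mesh $\nu$ between $v_i$ and $v_{i+1}$, but not on the flex $X\Xi$. These three functionals sum to zero, a contradiction.

A non-exceptional beam on a junction has at least two rows. So a junction contributes at most 2 to $\sum(4-\deg b)$, and each exceptional beam at most 2 more. Each junction lies on a mesh of length at least~6, or its diagonal lies on two meshes of length at least~5. Since crosses have a clear end, a mesh that meets $j\ge2$ junctions has $l\ge4j$, and so $l-4\ge2j$. Hence $\sum(4-\deg b)\le6+\sum(l-4)$, which contradicts~\eqref{euler}. This proves the claim.

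If all meshes have length 4 and the virtual row is absent, Lemma~\ref{four} confines the frame to a tile or to a small cycle with its center. These carry no stress in Case~2. By Lemma~\ref{split} and induction, there is no stress without the virtual row. So the given stress cannot split, and all its meshes have length~4. Its frame has no merged beams, so a mesh at the virtual row contains a path of length~3 from $v$ to~$f$. This contradicts cleanness.
\end{proof}

\subsection{Typical Rows Can Be Removed}
For an irreducible polynomial $\pi$, let $\mathcal O$ be the ring of rational functions whose denominator is prime to $\pi$. A \emph{$\pi$-stress} of a piece is a stress whose coefficients are rational functions modulo $\mathcal O$. Its \emph{order} at a row is the order of the pole along $\pi$. The terms of highest order form a stress modulo~$\pi$.

Call a row $e$ of a piece \emph{good} if, for every $\pi$, every $\pi$-stress with flow on $e$ can be restricted to a set of rows containing $e$ so that it becomes a $\pi$-stress without links.

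\begin{lemma}\label{good}
A piece reduces to the set $\Pi_0$ of its rows that are not good.
\end{lemma}
\begin{proof}
Fix $\pi$, and let $\varphi$ be an assignment over $\mathcal O$ without defect on $\Pi_0$. Every $\pi$-stress is a sum of $\pi$-stresses without links and one whose rows lie in $\Pi_0$. So it annihilates the defects of $\varphi$. Over the discrete valuation ring $\mathcal O$, this means that some correction has the same defects. The assignments in question form a direct summand of a free module, so the correction is given by a matrix over~$\mathcal O$.

The polynomials $F$ for which the defects of $F\varphi$ can be matched by a polynomial matrix form an ideal. We have shown that no $\pi$ divides all of them, so two of them are coprime. For $F_0$ take a minor that certifies the generic rank of the equations imposed on $\varphi$.
\end{proof}

We record a criterion for being good. Take the rows with flow that can be reached from $e$ without passing through a hub. Suppose that they lie in a typical ball and meet no link except at hubs. Restrict the $\pi$-stress to these rows. The imbalances at the hubs sum to zero, so with at most one hub they vanish. With two hubs of the same kind they vanish too, unless $\pi$ is the difference of their positions. That case is excluded by Lemma~\ref{same}, and hubs of different kinds are excluded by Lemma~\ref{mixed}.

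\begin{proof}[Proof of Theorem~\ref{reduce}]
Suppose that (i) fails for every $r$, with counterexamples $K$ of $m\ge r$ rows. For a piece $\Pi$, let $k(\Pi)$ be the number of consecutive pairs of rows with exactly one row in $\Pi$. By repeated use of the planar separator theorem~\cite{LT}, divide the non-root rows into connected pieces of at most $r$ rows with $\sum k(\Pi)=O(m/\sqrt r)=o(m)$. Apply Lemma~\ref{typical} to the graphs $K$. Crosses have bounded degree, so they are not hubs. By Lemma~\ref{good}, it suffices to show that a typical row $e$ is good in its piece~$\Pi$.

\emph{Step 1: Few polynomials matter.} Call a row \emph{free} in a piece if no generic stress has flow on it. Equivalently, some polynomial correction has its only defect $\lambda\ne0$ at this row. A correction for a piece is also one for every larger piece, and the order of a $\pi$-stress at the row is at most the multiplicity of $\pi$ in $\lambda$. By Lemma~\ref{generic}, all but $O(k(\Pi'))$ rows of any piece $\Pi'$ are free.

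Divide $K$ once more, into pieces of a large bounded size. A typical row $e$ is free in its small piece, and this piece lies in $\Pi$. So the order at $e$ is bounded, and it is zero unless all variables of $\pi$ belong to the small piece. This piece meets at most two hubs, and its other cells have degree at most some constant~$D$.

\emph{Step 2: $\pi$ involves a position of a cell $b$ of degree at most $D$.} For a set $Z$ of cells of degree at most $D$, delete the rows at $Z$ from $\Pi$. Let $B(Z)$ consist of the deleted rows and those that are not free in the rest. This set grows with $Z$, and $|B(Z)|\le c\,k(\Pi)+cD|Z|$ for a constant $c$. Put $\rho=2cD$, and choose $Z$ to maximize $|B(Z)|-\rho|Z|$. Then
\[|B(Z)|\le2c\,k(\Pi)\qquad\text{and}\qquad|B(Z+b)\setminus B(Z)|\le\rho\quad\text{for every }b.\]
A row outside $B(Z+b)$ has a defect $\lambda$ that does not involve the positions of $b$. So every $\pi$-stress has its flow in $B(Z+b)$. The sets $B(Z)$ contain $o(m)$ rows in total. Hence the paths of $\rho+1$ rows from a typical $e$ that do not pass through hubs stay in a typical ball, away from $B(Z)$ and from the boundary of $\Pi$. At most $\rho$ rows with flow can therefore be reached from $e$, and our criterion applies.

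\emph{Step 3: $\pi$ involves only hubs.} Finitely many $\pi$ have positive order at $e$, and their set is invariant under translations of both axes. So $\pi$ is the difference of the positions of two hubs of the same kind, and $e$ lies in a clean strip inside $\Pi$. Let the order of a cut be the largest order of a $\pi$-stress at a row of its inner cells. By the first part of Lemma~\ref{same}, no row between two cuts has a larger order than both.

Consider the cuts of a given order $j\ge1$ in the strip. A general combination of $\pi$-stresses attains this order at all of them. Apply the second part of Lemma~\ref{same} to its leading terms between the first and the last of these cuts. A cell with flow has a row with flow that is not at a hub. So the number of these cuts is bounded independently of the length of the strip, and strips can be taken arbitrarily long. Thus only $o(m)$ cuts have order $j$. By Step~1, typical cuts have bounded order, and hence order~0. A typical row lies between two such cuts, and no $\pi$-stress has flow on it.

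This proves (i). For (ii), apply Lemma~\ref{typical} to the graphs $Q$ of a sequence of counterexamples. The vertices of degree at most 6 account for a positive fraction of the contacts, so we can choose a typical one as $t'$. Let the piece consist of all rows of $K$ that can be reached from $t'$ without passing through a hub. Whatever $K$ and the crosses are, it lies in a typical ball, contains no root row, and has links only at hubs. By our criterion, all its rows are good.
\end{proof}

\paragraph{Wrap-up.}
The choices are made in the following order. Lemma~\ref{sites} fixes $r_0$, which fixes the constant in Lemma~\ref{sparse} and then $r$. For a given reduced graph we choose $t'$, the sites, and the crosses. These determine the chain $K_0\supset\dots\supset K_N$ and the set $U$. Only then do we choose the final positions and round. The proof of Theorems~\ref{main} and~\ref{caps} is complete.

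\section{Conclusion}
We have shown that $(\log n)^{O(1)}$ bits per integer coordinate suffice for every three-dimensional polytope. We have not shown that $O(\log n)$ bits suffice, and the existence of a polynomial grid remains open. Our construction has three recursions of logarithmic depth: for the lobes, for the tripods, and for the rounding. Each of them loses more than a constant factor per level. In addition, the common denominator of Lemma~\ref{sieve} contains all primes up to a power of $\log n$.

\paragraph{Lower Bounds.}
The best known lower bound is $\Omega(n^{3/2})$. It holds already for a single face with $\Omega(n)$ vertices~\cite{An,IS}.

\paragraph{Extensions.}
Theorem~\ref{caps} allows a prescribed tetrahedron. Given four affinely independent integer points, every rooted graph has a cap in their convex hull with vertices in $\Z^3/M(n)$. There is no analog of Theorem~\ref{main} in dimension four, where some polytopes have no rational realization at all~\cite{RG}.

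\end{document}
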